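\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\newcommand{\BB}{\mathbb B}
\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\fg}{\mathfrak g}

\begin{document}
\title{Hyperbolicity of compact Shimura varieties without level structure}
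\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Let $\DD$ be a bounded symmetric domain. We prove that the conclusion of the Green--Griffiths--Lang conjecture holds for $\Gamma\backslash\DD$ for all but finitely many conjugacy classes of irreducible cocompact congruence lattices $\Gamma$. Torsion is allowed, and the commensurability class may vary. For balls and for the bidisc the exceptional set can be taken to be totally geodesic. As a consequence, with finitely many exceptions, the minimal model of a compact Shimura surface is obtained by contracting totally geodesic curves and curves in the resolution of its singularities.
\end{abstract}

\section{Introduction}
We call a projective variety $X$ \emph{hyperbolic modulo} a Zariski closed subset $Z$ if $Z$ contains the image of every non-constant holomorphic map $\CC\to X$, as well as every subvariety of positive dimension which is not of general type. The Green--Griffiths--Lang conjecture predicts that a variety of general type is hyperbolic modulo some $Z\neq X$ (see \cite{Lang}).

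Let $X_\Gamma=\Gamma\backslash\DD$ be a compact quotient of a bounded symmetric domain. If $\Gamma$ is torsion-free, one can take $Z=\emptyset$ (see \cite{BD}). Many natural arithmetic groups have torsion, however, and then $X_\Gamma$ may even be rational. The results of Nadel \cite{Nadel}, Rousseau \cite{Rousseau} and Brunebarbe \cite{Brunebarbe} on locally symmetric varieties require passing to a sufficiently deep covering. Singular quotients are studied by Cadorel, Diverio and Guenancia \cite{CDG}, who show that their subvarieties are of general type in an orbifold sense. A finiteness statement without level structure is known for curves (see \cite{LMR}). In higher dimension the closest result is due to Cadorel, Rousseau and Taji \cite{CRT}, who prove the conjecture on entire curves for Hilbert modular varieties, with finitely many exceptions. In this note we treat the compact quotients of an arbitrary domain.\\

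\noindent\textbf{Theorem A} (see Theorems \ref{large} and \ref{bounded}) Let $\DD$ be a bounded symmetric domain. For all but finitely many conjugacy classes of irreducible cocompact congruence lattices $\Gamma<\Aut(\DD)^\circ$, the variety $X_\Gamma$ is hyperbolic modulo a proper closed subset $Z$. If the degree of the field of definition of $\Gamma$ exceeds a constant depending only on $\DD$, one can take $Z=\emptyset$.\\

One also wants to know what $Z$ is. For Hilbert modular surfaces a conjecture of Hirzebruch asserts that the minimal model is reached by contracting certain modular curves and resolution curves (see \cite[Ch.~VII]{vdG}). The next result gives a counterpart for quaternionic Shimura surfaces and compact Picard modular surfaces.\\

\noindent\textbf{Theorem B} (see Theorem \ref{special} and Corollary \ref{surfaces}) Let $\DD$ be a ball $\BB^n$, $n\geq2$, or the bidisc $\HH^2$. After excluding finitely many further classes, the set $Z$ in Theorem A can be taken to be a finite union of totally geodesic subvarieties, whose diameters are bounded in terms of $\DD$. In dimension two, every curve contracted by the map from the minimal resolution of $X_\Gamma$ to its canonical model is therefore totally geodesic or lies over a singular point.\\

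We do not treat lattices with cusps, and we do not compute the finite sets of exceptions.

As in \cite{Nadel,Rousseau,CRT}, we multiply the invariant metric by a function which vanishes where the quotient map ramifies. In large degree we construct this function from potentials in the style of Hwang and To \cite{HT} and from the arithmetic Margulis lemma \cite{FHR}. In bounded degree we combine a dimension count like that of Tai \cite{Tai} with Benjamini--Schramm convergence \cite{ABB}. For Theorem B we show that fixed points can be crowded only near isolated totally geodesic submanifolds. A repulsion principle of this kind was used for products of modular curves by Bakker and Tsimerman \cite{BT}.

\section{Arithmetic quotients of bounded symmetric domains}
Let $n=\dim\DD$ and $G=\Aut(\DD)^\circ$, with Cartan decomposition $\fg=\mathfrak k\oplus\mathfrak p$. Constants denoted by $C$ depend only on $\DD$. We use the metric given by the Killing form. Its Ricci curvature is $-1/2$, and an orthonormal pair $\xi,\eta\in\mathfrak p$ has sectional curvature $-|[\xi,\eta]|^2$. The complex structure is $J=\operatorname{ad}z$ for some $z\in\mathfrak k$. Pairing with $z$ gives
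\begin{equation}\label{bracket}
|[\xi,\eta]|\geq c\,|\langle J\xi,\eta\rangle|,\qquad c=1/|z|.
\end{equation}
In particular the holomorphic sectional curvature is at most $-c^2$. We put $\varepsilon=c^2/2n$.

The Levi form of a function $u$ is $\cL u(\xi)=\Hess u(\xi,\xi)+\Hess u(J\xi,J\xi)$. We write $\cL u\geq a$ if $\cL u(\xi)\geq a|\xi|^2$ for all $\xi$. For quasi-plurisubharmonic $u$ this is meant in the sense of currents.

From now on, \emph{lattice} means irreducible cocompact arithmetic lattice in $G$. A lattice $\Gamma$ comes from an adjoint absolutely simple group over a totally real field, whose degree $d$ we call the \emph{degree} of $\Gamma$. Let $\mathbf G$ be the restriction of scalars of this group to $\QQ$. Then $\mathbf G(\RR)^\circ$ is the product of $G$ and a compact group, and $\Gamma$ is an arithmetic subgroup of $\mathbf G(\QQ)$. It projects injectively to each simple factor of $G$. Since $\mathbf G$ is anisotropic, its $\QQ$-subgroups are reductive and all elements of $\Gamma$ are semisimple. We say that $\Gamma$ is a \emph{congruence lattice} if it contains the image of a congruence subgroup of the simply connected covering of $\mathbf G$.

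Let $m$ be the largest order of a finite subgroup of $\Gamma$. Let $\cF$ be the family of the sets $\Fix(\gamma)\subset\DD$, where $\gamma\in\Gamma\setminus\{1\}$ has finite order. It is a locally finite family of totally geodesic complex submanifolds. For $F\in\cF$ let $r_F=\dist(\,\cdot\,,F)$. Finally, put
$$
T(x,R)=\{\gamma\in\Gamma\mid \dist(x,\gamma x)\leq R\},\qquad \Gamma(x,R)=\langle T(x,R)\rangle .
$$
At most $|T(x,2R)|-1$ members of $\cF$ come within distance $R$ of $x$.

\begin{lemma}\label{count}
\begin{enumerate}
\item If $\Gamma(x,R)$ is virtually nilpotent, then $|T(x,R)|\leq C(d(1+R))^C$. In particular $m\leq Cd^C$.
\item For each $d_0$ there is a neighbourhood of $1$ in $G$ which meets every lattice of degree at most $d_0$ trivially. For these lattices $|T(x,R)|$ is bounded in terms of $d_0$ and $R$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $N=\dim G$. The eigenvalues of $\Ad\gamma$ on $\fg_\CC$ are algebraic units of degree at most $Nd$. Each of their conjugates is again such an eigenvalue or has modulus one. If $d$ is bounded and $\gamma$ lies in a compact set, there are only finitely many possible eigenvalues. As $\gamma$ is semisimple, (2) follows.

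A virtually solvable subgroup of $\mathrm{GL}_N(\CC)$ has a triangularizable subgroup of index bounded in terms of $N$ (Mal'cev--Platonov, see \cite{Wehrfritz}). In the situation of (1) this subgroup $A$ consists of semisimple elements, so it is diagonalizable. It is enough to count the elements of $A$ which move $x$ by at most $2R$. The logarithms of the moduli of the eigenvalues define a homomorphism $A\to\RR^N$, which sends these elements into a ball of radius $CR$. By Dobrowolski's theorem \cite{Dobrowolski}, a non-zero algebraic integer of degree at most $Nd$ which is not a root of unity has a conjugate of modulus at least $1+1/(Cd^2)$. Hence the image of $A$ is $1/(Cd^2)$-separated. The eigenvalues of an element of the kernel are roots of unity of degree at most $Nd$, and there are at most $Cd^4$ of these. This proves the bound. Taking $R=0$ bounds $m$.
\end{proof}

The next result rests on Breuillard's height gap theorem \cite{Breuillard}.

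\begin{lemma}[arithmetic Margulis lemma, see \cite{FHR}]\label{margulis}
There is $\mu>0$, depending only on $\DD$, such that $\Gamma(x,\mu d)$ is virtually nilpotent for every lattice $\Gamma$ of degree $d$ and every $x\in\DD$.
\end{lemma}

\subsection{A criterion for hyperbolicity}
We state the criterion so that it also applies to curves and subvarieties inside the branch locus.

\begin{lemma}\label{criterion}
Let $w\leq0$ be a $\Gamma$-invariant quasi-plurisubharmonic function on $\DD$ whose polar set is the preimage of a Zariski closed set $Z\subset X_\Gamma$. Let $(u_F)_{F\in\cF}$ be a $\Gamma$-equivariant family of quasi-plurisubharmonic functions $u_F\leq0$ with locally finite supports, such that $u_F$ is finite outside $F$. Assume that
\begin{enumerate}
\item $w+u_F\leq m\log r_F+O(1)$ locally near $F$, for every $F\in\cF$;
\item $\cL\big(w+\sum_{F\in\cF'}u_F\big)\geq-\varepsilon$ for every subfamily $\cF'\subset\cF$.
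\end{enumerate}
Then $X_\Gamma$ is hyperbolic modulo $Z$.
\end{lemma}
\begin{proof}
Let $f\colon V\to X_\Gamma$ be a non-constant holomorphic map from $V=\CC$, or a resolution of a subvariety of positive dimension. Put $p=\dim V$ and assume $f(V)\not\subset Z$. Outside a proper analytic subset of $V$ there are local lifts $h$ of $f$ to $\DD$. They are unique up to the action of $\Gamma$, and they are immersions at general points. Let $\rho$ be the determinant of the Hermitian metric induced by $h$, in local coordinates on $V$, and put
$$
\theta=\log\rho+2p\Big(w\circ h+\sum_{F\not\supset\,\mathrm{im}\,h}u_F\circ h\Big).
$$
This does not depend on the choice of $h$, and it is not identically $-\infty$.

The bisectional curvature of $\DD$ is non-positive and does not increase on complex submanifolds. So the induced metric has Ricci curvature at most $-c^2$, which means $\cL\log\rho\geq2c^2$ with respect to this metric. By (2),
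\begin{equation}\label{curv}
\cL\theta\geq2c^2-2p\varepsilon\geq c^2 .
\end{equation}

We claim that $\theta$ is bounded above near a general point of any divisor $\{t_1=0\}$ of $V$. There $f$ has a holomorphic lift $h$ after a substitution $t_1=s^e$, and we choose $e$ minimal. The claim is clear if $e=1$. Otherwise let $\zeta$ be a primitive $e$-th root of unity. Then $h(\zeta s,t_2,\ldots,t_p)=\gamma h(s,t_2,\ldots,t_p)$ for some $\gamma\in\Gamma$. The set $F=\Fix(\gamma)$ contains $h(\{s=0\})$. By the minimality of $e$, it does not contain the image of $h$, and $e\leq m$. Now $r_F\circ h=O(|s|)$ and $\rho=O(|s|^{2-2e})$, so (1) gives
$$
\theta\leq(2-2e+2pm)\log|s|+O(1).
$$
This proves the claim. Consequently $\theta$ extends plurisubharmonically, first in codimension one and then everywhere.

If $V=\CC$, then \eqref{curv} gives $\Delta\theta\geq c^2\rho\geq c^2e^\theta$ on $\CC$ in the sense of distributions. This contradicts the Ahlfors--Schwarz lemma \cite[3.2]{Demailly}. If $V$ is projective, the functions $\theta$ are the weights of a singular metric on $K_V$. Its curvature is a positive current which dominates a K\"ahler form on a non-empty open set. Hence $K_V$ is big by \cite[Theorem 1.2]{Boucksom}.
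\end{proof}

\section{Lattices of large degree}

\begin{lemma}\label{pole}
For each $R\geq2$ there is a function $\varphi_R\colon[0,\infty)\to[-\infty,0]$ which is smooth on $(0,\infty)$, vanishes on $[R,\infty)$, equals $\log r+O(1)$ near $r=0$, and satisfies
$$
\cL(\varphi_R\circ r_F)\geq-Ce^{-cR}\qquad\text{for all } F\in\cF .
$$
\end{lemma}
\begin{proof}
Write $r=r_F$ and $\nu=\nabla r$, and let $\xi\perp\nu$ be a tangent vector at a point outside $F$. Since $F$ is totally geodesic, the second variation formula reads
$$
\Hess r(\xi,\xi)=\int_0^r\big(|Y'|^2+|[Y,\nu]|^2\big)\,dt .
$$
Here $Y$ is a Jacobi field along the perpendicular from $F$, with $Y(0)$ tangent to $F$ and $Y(r)=\xi$. The field $J\nu$ is parallel along this geodesic, and it is normal to $F$ because $F$ is complex. So $y=\langle Y,J\nu\rangle$ vanishes at $t=0$, and \eqref{bracket} gives
$$
\Hess r(\xi,\xi)\geq\int_0^r(y'^2+c^2y^2)\,dt\geq c\coth(cr)\,\langle\xi,J\nu\rangle^2 .
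$$
This holds for all $\xi$, because $\nu$ lies in the kernel of $\Hess r$. For non-decreasing $\varphi$ we obtain
$$
\cL(\varphi\circ r)(\xi)\geq\big(\varphi''+c\coth(cr)\varphi'\big)\big(\langle\xi,\nu\rangle^2+\langle\xi,J\nu\rangle^2\big).
$$
Choose a smooth function $\beta$ with $\beta=1$ on $[0,R-1]$, $\beta=0$ on $[R,\infty)$ and $-2\leq\beta'\leq0$. Define $\varphi_R$ by $\varphi_R'=c\beta/\sinh(cr)$ and $\varphi_R(R)=0$. The first factor on the right then equals $c\beta'/\sinh(cr)\geq-Ce^{-cR}$. It vanishes for $r\leq1$, so $\varphi_R\circ r$ extends plurisubharmonically across $F$.
\end{proof}

The functions $u_F=m\,\varphi_R\circ r_F$ satisfy condition (1) of Lemma \ref{criterion} for any $w\leq 0$. For every $\cF'\subset\cF$ we have, at a point $x$,
\begin{equation}\label{error}
\cL\Big(\sum_{F\in\cF'}u_F\Big)\geq-Cm\,e^{-cR}\,|T(x,2R)| .
\end{equation}

\begin{thm}\label{large}
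There is $d_0$, depending only on $\DD$, with the following property. If $\Gamma$ is a lattice of degree $d>d_0$, congruence or not, then $X_\Gamma$ is Kobayashi hyperbolic and all its subvarieties are of general type.
\end{thm}
\begin{proof}
Take $R=\mu d/2$. By Lemmas \ref{count} and \ref{margulis}, the right hand side of \eqref{error} is at least $-Cd^Ce^{-c\mu d/2}$. This exceeds $-\varepsilon$ for large $d$. Now apply Lemma \ref{criterion} with $w=0$, and then Brody's theorem.
\end{proof}

\section{Finiteness results in bounded degree}
Fix $d_0$ as in Theorem \ref{large}, and let $\cC$ be the set of congruence lattices of degree at most $d_0$. The number $m$ is bounded on $\cC$. In general $\cC$ meets infinitely many commensurability classes.

\begin{lemma}\label{tuples}
Fix $R$ and $l$. The $l$-tuples of elements of $T(x,R)$, for all $\Gamma\in\cC$ and $x\in\DD$, lie in finitely many orbits under simultaneous conjugation by $G$. These orbits are closed in $G^l$.
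\end{lemma}
\begin{proof}
Such a tuple generates a group with reductive Zariski closure, which therefore acts semisimply on $\fg_\CC$. Its orbit under $\mathrm{GL}(\fg_\CC)$ is closed, and is determined by the traces of the words of bounded length \cite{Procesi}. As in the proof of Lemma \ref{count}, these traces take only finitely many values. By Richardson's tangent space argument \cite{Richardson67,Richardson88}, the $G$-orbits are open in the intersection of a $\mathrm{GL}(\fg_\CC)$-orbit with $G^l$. They are thus its connected components, which are finite in number.
\end{proof}

The congruence property enters only through the next lemma.

\begin{lemma}\label{closure}
Let $\Lambda$ be a subgroup of a lattice, and let $H$ be the derived group of the identity component of its Zariski closure in $G$. There is a discrete cocompact subgroup $\Lambda^*<H$ which is contained in every congruence lattice containing $\Lambda$.
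\end{lemma}
\begin{proof}
Let $\Gamma\supset\Lambda$ be a congruence lattice, with $\QQ$-group $\mathbf G$. The $\QQ$-span of $\Ad\mathbf G(\QQ)$ in $\End(\operatorname{Lie}\mathbf G)$ is a simple algebra, so it embeds in $\End(\fg)$. Hence the Zariski closure $\mathbf L$ of $\Lambda$ in $\mathbf G$ is also its closure in the unit group of the $\QQ$-algebra spanned by $\Ad\Lambda$ in $\End(\fg)$. In particular, neither $\mathbf L$ nor the map $\mathbf L(\RR)^\circ\to G$ depends on $\Gamma$.

Let $\mathbf H$ be the simply connected covering of the derived group of $\mathbf L^\circ$. It is anisotropic, and $\mathbf H(\RR)$ maps onto $H$ with compact kernel. Commutators of elements of $\Lambda\cap\mathbf L^\circ$ lift canonically to $\mathbf H(\QQ)$. They generate a Zariski dense subgroup $\widetilde\Lambda$ of an arithmetic group. By strong approximation for Zariski dense subgroups \cite{Nori}, the closure $U$ of $\widetilde\Lambda$ in $\mathbf H(\mathbb A_f)$ is compact and open.

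The preimage of $\Gamma$ in $\mathbf H(\QQ)$ contains a congruence subgroup, so it is closed in the congruence topology. As it contains $\widetilde\Lambda$, it contains $\mathbf H(\QQ)\cap U$. Let $\Lambda^*$ be the image of this arithmetic group in $H$.
\end{proof}

\begin{cor}\label{dense}
For each $R$, only finitely many conjugacy classes of $\Gamma\in\cC$ have a point $x$ for which $\Gamma(x,R)$ is Zariski dense in $G$.
\end{cor}
\begin{proof}
By Lemmas \ref{count}(2) and \ref{tuples}, there are finitely many possibilities for $\Lambda=\Gamma(x,R)$ up to conjugacy. If $\Lambda$ is Zariski dense, then $\Lambda^*$ is cocompact in $G$. Such a group lies in only finitely many discrete subgroups of $G$ \cite{Wang}.
\end{proof}

Next we prove Benjamini--Schramm convergence for $\cC$. Many cases of it are in \cite{ABB,Raimbault,Levit}, and we follow the method of \cite{ABB}.

\begin{lemma}\label{thin}
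Let $\Gamma_i\in\cC$ be pairwise non-conjugate. Then the proportion of the volume of $X_{\Gamma_i}$ on which $T(x,2)\neq\{1\}$ tends to zero.
\end{lemma}
\begin{proof}
Conjugating $\Gamma_i$ by a random point of $G/\Gamma_i$ defines a conjugation invariant probability measure on the compact Chabauty space of closed subgroups of $G$. Let $\lambda$ be a limit of a subsequence of these measures. By Lemma \ref{count}(2), it is supported on discrete subgroups, and it suffices to show that it is concentrated on the trivial group.

Let $\Lambda$ be in the support of $\lambda$. It is a limit of conjugates of the $\Gamma_i$. By Lemma \ref{tuples}, each finite subset of $\Lambda$ can be conjugated into infinitely many $\Gamma_i$. In particular $\Lambda$ projects injectively to every simple factor of $G$. The Borel density theorem for invariant random subgroups (\cite{ABB} for simple $G$, \cite{GL} in general) states that the Zariski closure of $\Lambda$ is almost surely normal in $G$. So $\Lambda$ is almost surely trivial or Zariski dense. In the second case a finite subset of $\Lambda$ already generates a Zariski dense group. This contradicts Corollary \ref{dense}.
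\end{proof}

\begin{thm}\label{bounded}
For all but finitely many conjugacy classes of $\Gamma\in\cC$, the variety $X_\Gamma$ is hyperbolic modulo a proper closed subset.
\end{thm}
\begin{proof}
Fix an integer $M\geq1$ such that $m/2M\leq\varepsilon$ for all $\Gamma\in\cC$. Choose a torsion-free normal subgroup $\Gamma'\subset\Gamma$ of finite index. Put $X'=X_{\Gamma'}$ and let $K$ be its canonical bundle. The members of $\cF$ project to finitely many submanifolds $F_1,\ldots,F_l$ of $X'$, each a component of the fixed locus of an element of $\Gamma/\Gamma'$. We give points the volume one.

Since the curvature is non-positive, the tube of radius one around $F_i$, counted with multiplicity, has volume at least $\vol(F_i)/C$. Therefore
\begin{equation}\label{volumes}
\sum_i\vol(F_i)\leq C\int_{X'}\big(|T(x,2)|-1\big)\,d\!\vol .
\end{equation}
By Lemmas \ref{count}(2) and \ref{thin}, the right hand side is an arbitrarily small fraction of $\vol(X')$ once finitely many classes are excluded.

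Let $p=\dim F_i$ and let $N_i$ be the normal bundle of $F_i$. For a section of $K^k$, vanishing to order $kM$ along $F_i$ imposes at most
$$
\sum_{j<kM}h^0\big(F_i,K^k\otimes\operatorname{Sym}^jN_i^*\big)
$$
linear conditions. As $F_i$ is totally geodesic, the curvature of the $j$-th bundle is bounded by $C(k+j)$. For large $k$ the mean value inequality on balls of radius $(k+j)^{-1/2}$ gives $|\sigma(x)|^2\leq C(k+j)^p\|\sigma\|_2^2$ for its holomorphic sections. Hence the $j$-th term is at most $C(k+j)^p\vol(F_i)$ times the rank, and the rank is at most $(j+1)^{n-p-1}$. Altogether the submanifolds $F_i$ impose at most $CM^nk^n\sum_i\vol(F_i)$ conditions.

On the other hand $h^0(X',K^k)\geq k^n\vol(X')/C$ for large $k$. By \eqref{volumes}, outside finitely many classes there is a non-zero $\sigma\in H^0(X',K^k)$ which vanishes to order $kM$ along all $F_i$. Scale it so that $|\sigma|\leq1$, and put
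$$
w=\frac{m}{kM\,[\Gamma:\Gamma']}\sum_{\gamma\in\Gamma/\Gamma'}\log|\gamma^*\sigma| .
$$
Since $\cL\log|\sigma|\geq-k/2$, we have $\cL w\geq-m/2M\geq-\varepsilon$. Moreover $w\leq m\log r_F+O(1)$ near each $F\in\cF$. So Lemma \ref{criterion} applies with $u_F=0$.
\end{proof}

Theorems \ref{large} and \ref{bounded} together give Theorem A.

\section{The exceptional set for balls and for the bidisc}
In this section $\DD$ is $\BB^n$ with $n\geq2$, or $\HH^2$.

\begin{definition}
A \emph{slice} of $\BB^n$ is a complete connected totally geodesic submanifold, different from $\BB^n$, of real dimension at least two. A \emph{slice} of $\HH^2$ is the graph of an isometry of $\HH$.
\end{definition}

A slice is either complex or totally real. Let $\Lambda$ be a subgroup of a lattice which is neither virtually nilpotent nor Zariski dense. Then $\Lambda$ fixes no point at infinity, and it preserves a slice $S(\Lambda)$ on which the group $H$ of Lemma \ref{closure} is transitive. For the ball, $S(\Lambda)$ is the smallest totally geodesic submanifold whose boundary contains the limit set (see \cite[\S4.4]{CG}). For the bidisc both projections of $\Lambda$ are Zariski dense, so by Goursat's lemma $\Lambda$ lies in the graph of a unique automorphism of $\mathrm{PSL}_2(\RR)$. In this case $S(\Lambda)$ is the graph of the corresponding isometry. In both cases $S(\Lambda^*)=S(\Lambda)$, and an inclusion $\Lambda\subset\Lambda'$ of two such groups implies $S(\Lambda)\subset S(\Lambda')$.

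\begin{lemma}\label{bump}
Given $B,D,\delta>0$ there is $\ell>0$ such that every slice $S$ carries a quasi-plurisubharmonic function $w_S\leq0$ on $\DD$ with the following properties.
\begin{enumerate}
\item The assignment $S\mapsto w_S$ is $G$-equivariant, and $w_S$ is supported within distance $\ell$ of $S$.
\item $\cL w_S\geq B$ within distance $D$ of $S$, and $\cL w_S\geq-\delta$ everywhere.
\item The polar set of $w_S$ is $S$ if $S$ is complex, and is empty otherwise.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $z=(z',z'')$ on the ball, and use the unit disc model with coordinates $z_1,z_2$ on the bidisc. Up to the action of $G$ the slices are the following. To each of them we attach a function $\psi$.
$$
\renewcommand{\arraystretch}{1.6}
\begin{array}{|c|c|c|}
\hline
\DD & S & e^{\psi}\\ \hline
\BB^n & z''=0 & |z''|^2/(1-|z|^2)\\ \hline
\BB^n & z''=0,\ z'\text{ real} & \big(|1-\sum_j (z'_j)^2|+|z''|^2\big)/(1-|z|^2)\\ \hline
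\HH^2 & z_1=z_2 & |z_1-z_2|^2/\big((1-|z_1|^2)(1-|z_2|^2)\big)\\ \hline
\HH^2 & z_1=\bar z_2 & |1-z_1z_2|^2/\big((1-|z_1|^2)(1-|z_2|^2)\big)\\ \hline
\end{array}
$$
The logarithms of the numerators are plurisubharmonic, and the denominators give K\"ahler potentials. So $\cL\psi\geq\kappa$ for a constant $\kappa>0$. The four expressions are $\sinh^2$, $\cosh$, $\sinh^2$ and $\cosh^2$ of a constant multiple of the distance to $S$. Hence $\psi$ tends to infinity with this distance, and its gradient is bounded on $\{\psi\geq1\}$.

Choose $\tau\geq1$ such that $\psi\leq\tau$ within distance $D$ of $S$. Given $\eta>0$, take a smooth non-decreasing function $\chi$ which vanishes for large arguments and satisfies $\chi''\geq-\eta$ everywhere and $\chi'=B/\kappa$ on $(-\infty,\tau]$. For small $\eta$ the function $w_S=\chi\circ\psi$ has all the properties.
\end{proof}

\begin{thm}\label{special}
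There is a constant $D$, depending only on $\DD$, such that for all but finitely many conjugacy classes of congruence lattices, $X_\Gamma$ is hyperbolic modulo a finite union of proper totally geodesic subvarieties of diameter at most $D$.
\end{thm}
\begin{proof}
By Theorem \ref{large} we may assume $\Gamma\in\cC$. Let $u_F=m\,\varphi_R\circ r_F$. By Lemma \ref{count}(1) we can choose $R$, independently of $\Gamma$, so that the right hand side of \eqref{error} is at least $-\varepsilon/2$ whenever $\Gamma(x,2R)$ is virtually nilpotent. Call the remaining points $x$ \emph{crowded}. By Lemma \ref{count}(2), at these points the right hand side is at least $-B$, where $B$ does not depend on $\Gamma$.

We define radii $R_0=2R<R_1<\ldots<R_{2n}$ inductively. Suppose that $R_j$ is given. By Lemmas \ref{count}(2) and \ref{tuples} there are finitely many sets $T(x,R_j)$ up to conjugacy. Consider those for which $\Lambda=\Gamma(x,R_j)$ is neither virtually nilpotent nor Zariski dense. Since $\Lambda$ fixes no point at infinity, the points moved by at most $R_j$ by all its generators form a bounded set. With Lemma \ref{closure} we obtain a constant $D_j\geq R_j$ such that in all these cases
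$$
\dist(x,S(\Lambda))\leq D_j,\qquad \Lambda^*\subset\Gamma,\qquad \operatorname{diam}\big(\Lambda^*\backslash S(\Lambda)\big)\leq D_j .
$$
Let $\ell_j$ and $w_{S,j}$ be given by Lemma \ref{bump} for $B$, $D_j$ and $\delta=\varepsilon/4n$. Put $R_{j+1}=7D_j+4\ell_j$.

By Corollary \ref{dense}, after excluding finitely many classes, no group $\Gamma(x,R_{2n})$ is Zariski dense. A crowded point $x$ then determines slices $S_j(x)=S(\Gamma(x,R_j))$, and
$$
S_0(x)\subset S_1(x)\subset\ldots\subset S_{2n}(x).
$$
Their real dimensions are less than $2n$, so two consecutive ones coincide. For $j<2n$ let $\cS_j$ be the set of all $S_j(x)$ with $x$ crowded and $S_j(x)=S_{j+1}(x)$. This set is $\Gamma$-invariant.

We claim that distinct members of $\cS_j$ have distance greater than $2\ell_j$.Let $S=S_j(x)$ and $S'=S_j(x')$ be members of $\cS_j$, with $x,x'$ as in its definition. Suppose that $y\in S$ and $y'\in S'$ have distance at most $2\ell_j$. After moving $y,y',x'$ and $S'$ by an element of $\Gamma(x,R_j)^*$, we may assume $\dist(x,y)\leq2D_j$. The group $\Gamma(x',R_j)^*$ is generated by its elements which move $y'$ by at most $3D_j$. These move $x$ by at most $3D_j+2(2D_j+2\ell_j)=R_{j+1}$. Hence $S'\subset S_{j+1}(x)=S$. By symmetry $S=S'$, which proves the claim.

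Now put
$$
w=\sum_{j<2n}\ \sum_{S\in\cS_j}w_{S,j}.
$$
By the claim, for each $j$ the summands have disjoint supports. So $\cL w\geq-\varepsilon/2$ everywhere. A crowded point lies within distance $D_j$ of a member of $\cS_j$ for some $j$, and there $\cL w\geq B-\varepsilon/2$. Together with \eqref{error}, this gives condition (2) of Lemma \ref{criterion}.

The polar set of $w$ is the union of the complex slices in the families $\cS_j$. These families are locally finite, and each member of $\cS_j$ has a cocompact stabilizer with quotient of diameter at most $D_j$. The theorem follows with $D=\max_jD_j$.
\end{proof}

\begin{cor}\label{surfaces}
Let $\DD$ be $\BB^2$ or $\HH^2$, and let $Y_\Gamma$ be the minimal resolution of $X_\Gamma$. For all but finitely many conjugacy classes of congruence lattices the following holds.
\begin{enumerate}
\item The surface $Y_\Gamma$ is of general type and contains only finitely many curves of geometric genus at most one. Each of them lies over a singular point or is the strict transform of a totally geodesic curve of diameter at most $D$.
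\item The minimal and the canonical model of $Y_\Gamma$ are obtained by contracting curves of these two kinds.
\end{enumerate}
If $\Gamma$ is any lattice of degree greater than $d_0$, then $Y_\Gamma$ is already minimal.
\end{cor}
\begin{proof}
A curve of geometric genus at most one contains the image of a non-constant map from $\CC$, so (1) follows from Theorem \ref{special}. All curves contracted in (2) are rational. If $d>d_0$, then by Theorem \ref{large} every rational curve on $Y_\Gamma$ lies over a singular point. None of these is a $(-1)$-curve, because the resolution is minimal.
\end{proof}

\section{Examples}
In bounded degree the exceptional set cannot in general be taken to be empty. Let $k_0=\QQ(\cos(2\pi/7))$. Let $A_0$ be the quaternion algebra over $k_0$ which is ramified exactly at two of the three real places. The norm one group of a maximal order $\mathcal O_0\subset A_0$, taken modulo $\pm1$, is the triangle group $\Delta$ of signature $(2,3,7)$.

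For a totally real quadratic extension $k$ of $k_0$, the algebra $A_0\otimes_{k_0}k$ is split at exactly two of its six real places. Choose a maximal order $\mathcal O\supset\mathcal O_0$ in it. Then $\Gamma=\mathcal O^1/\{\pm1\}$ is an irreducible cocompact congruence lattice acting on $\HH^2$, and it contains $\Delta$ diagonally. The image of $\Delta\backslash\HH\cong\PP^1$ is a totally geodesic rational curve on $X_\Gamma$. As $k$ varies, these lattices run through infinitely many commensurability classes. By Corollary \ref{surfaces}, all but finitely many of these surfaces are of general type and have only totally geodesic rational and elliptic curves.

\end{document}
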